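\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\df}{def}
\DeclareMathOperator{\hgt}{ht}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\Ent}{\mathsf{H}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fu}{\mathfrak{u}}

\begin{document}

\title[Thin sets and word metrics]{Counting reducible matrices and thin sets in the word metric}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that in a ball of any Cayley graph of $\SL(n,\Z)$ or $\Sp(2g,\Z)$, all but an exponentially small proportion of the matrices have characteristic polynomial with the largest possible Galois group, as do all their powers. This follows from a Hilbert irreducibility theorem for word metrics. It holds for every finitely generated Zariski dense group of integral points of a simply connected group of type $B$, $C$, $E_7$, $E_8$, $F_4$ or $G_2$, and under additional hypotheses in types $A$, $D$ and $E_6$.
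\end{abstract}

\maketitle

\section*{Introduction}

Rivin \cite{Rivin} showed that a long random word in the generators of $\SL(n,\Z)$ or $\Sp(2g,\Z)$ is very likely to have irreducible characteristic polynomial, with Galois group $S_n$ in the first case.\footnote{See \cite{JKZ} for random walks on other arithmetic groups, and \cite{GN} for balls defined by a matrix norm.} That model counts an element once for each word that represents it. Here we count each \emph{element} once, in the ball of an arbitrary word metric.\footnote{For mapping class groups and $\mathrm{Out}(F_n)$ the corresponding step is due to Choi (see \cite{Choi}) and, with an exponential rate, to Ding and Yang \cite{DY}. They use actions on hyperbolic spaces, which are not available for lattices of higher rank. For linear groups, Breuillard, Cornulier, Lubotzky and Meiri \cite{BCLM} showed that a large ball cannot be covered by few subvarieties.}

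Throughout, $G\subset\SL(N)$ is a connected, simply connected, absolutely almost simple group over $\Q$. The subgroup $\Gamma<G(\Z)$ is Zariski dense, $S$ is any finite symmetric generating set of $\Gamma$, and $\B_R$ is the set of elements of word length at most $R$. We make two assumptions.
\begin{enumerate}
\item[(H1)] $G$ is an inner form over a field $\Bbbk$ which is $\Q$ or imaginary quadratic.
\item[(H2)] If $G$ is of type $A$, then either $G(\mathbb R)=\SU(p,q)$, or $G=\SL(n)$ with $n$ odd, or $G=\SL(n)$ and $\Gamma$ has finite index in $\SL(n,\Z)$.
\end{enumerate}
Both are automatic in types $B$, $C$, $E_7$, $E_8$, $F_4$, $G_2$, and for split groups of types $D$ and $E_6$. Our main result, Theorem \ref{main}, is that every set $\mathcal Z\subset G(\Q)$ which is thin in the sense of Serre satisfies
\[
\frac{|\mathcal Z\cap\B_R|}{|\B_R|}=O(e^{-cR})\qquad\text{for some }c>0.
\]
There is no restriction on the rank, and outside type $A$ none on the index of $\Gamma$. Some simplicity assumption is needed, since a factor of $\Lambda\times\Lambda$ can have the full growth rate (compare \cite{SY}). We expect that (H1) and (H2) are not needed, but our proof does not remove them. The constant $c$ is not effective.

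The main step is to show that subgroups which are not Zariski dense grow more slowly than $\Gamma$. If one of them does not, we insert a generic element about once every $L$ letters of a long geodesic word. The choice of position gains entropy $\log L$ at bounded cost in length. This gives too many elements, provided the positions can be recovered from the product.\footnote{Insertion arguments are used in negative curvature, for example in \cite{DY}. Recovering a path with the help of a little extra information resembles the ``pin down'' method of \cite{CFFT}.} In rank $r$ a naive recovery costs $r\log L$, and most of our work goes into lowering this cost.

Sections \ref{products} and \ref{words} collect general facts on products of matrices and on geodesic words. In Sections \ref{cancellation} and \ref{rationality} we study an extremal counterexample, and in Section \ref{subgroups} we show, using the Appendix, that it cannot exist. Section \ref{thin} treats thin sets, and Section \ref{charpoly} treats characteristic polynomials.

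\section{Generalities on products of matrices}\label{products}

We work in $G(\C)$, where $\Gamma$ is discrete, and write $\fg$ for its Lie algebra. Fix a maximal torus, opposite maximal unipotent subgroups $U^\pm$, simple roots $\alpha_1,\dots,\alpha_r$, fundamental weights $\omega_i$ and fundamental representations $V_i$. Each $\omega_i$ is a combination of the simple roots with strictly positive coefficients. Representations carry norms invariant under a maximal compact subgroup, with orthogonal weight spaces. The Cartan decomposition is $g=\kappa e^{\mu(g)}\kappa'$ with $\mu(g)$ dominant, so that $\log\|g\|_{V_i}=\omega_i(\mu(g))$.

A \emph{vertex} of type $i$ is a line $E\subset V_i$ in the orbit of the highest weight line. Its stabilizer $P(E)$ is a maximal parabolic subgroup. We write $\fu(E)$ for the nilradical of its Lie algebra, $\fu_i^+$ for the standard such nilradical, and $\fu_i^-$ for the opposite one. We use two standard facts: $E$ is the only line of $V_i$ killed by $\fu(E)$, and $\fu_i^+$ is the ideal of $\mathrm{Lie}\,U^+$ generated by the root vector $e_{\alpha_i}$.

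Call a product $AB$ \emph{aligned} if $\mu(AB)=\mu(A)+\mu(B)+O(1)$. The next two lemmas are a version of Quint's generic product \cite{Quint}, which builds on \cite{AMS}.

\begin{lemma}\label{frame}
Let $g=be^m\beta$ with $b,\beta$ bounded and $m=\mu(g)+O(1)$. If $g=AB$ is aligned, then $B=b_1e^{\mu(B)}\beta$ with $b_1$ bounded.
\end{lemma}

\begin{proof}
Write $B\beta^{-1}=\kappa ne^a$ with $n\in U^-$, by the Iwasawa decomposition. Let $y$ be a unit lowest weight vector of $V_i$, of weight $\chi$. Then
\[
e^{\chi(\mu(B))}\ll\|B\beta^{-1}y\|\le\|A^{-1}\|\,\|g\beta^{-1}y\|\ll e^{\chi(\mu(B))}.
\]
Since $\|B\beta^{-1}y\|=e^{\chi(a)}$, we get $a=\mu(B)+O(1)$. It follows that $n$ sends each unit highest weight vector to a bounded vector. Hence $n$ is bounded.
\end{proof}

\begin{lemma}\label{generic}
For each $d$ there is a finite set $\Phi\subset\Gamma$ with the following property. Let $B=\kappa_1e^{\mu(B)}\kappa_2$ and $A=\kappa_3e^{\mu(A)}\kappa_4$. Suppose we are given at most $d$ polynomials $\varphi$ of degree at most $d$, each on $U^+$ or on $U^-$. Then for some $f\in\Phi$ we have $\kappa_4f\kappa_1=n^-tn^+$, with $n^\pm\in U^\pm$ and $t$ in the torus all bounded, and $|\varphi(n^\pm)|\gg\|\varphi\|$ for every $\varphi$.

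For such an $f$ we have $\mu(AfB)=\mu(A)+\mu(B)+O(1)$. If $AfB=A'B'$ is any aligned product, then
\begin{equation}\label{flat}
B'B^{-1}=b\,e^{\mu(B')-\mu(B)}\,n^+\kappa_1^{-1}\qquad\text{with $b$ bounded.}
\end{equation}
\end{lemma}

\begin{proof}
Normalize the polynomials to have norm $1$. Together with $\kappa_1,\kappa_4$ they range over a compact space. At each point of it, Zariski density gives an $f$ with $\kappa_4f\kappa_1$ in the big cell and no $\varphi(n^\pm)$ equal to zero. These conditions are open, so finitely many $f$ suffice.

Now $AfB=b_0e^{\mu(A)+\mu(B)}\beta$, where $b_0$ and $\beta=e^{-\mu(B)}n^+e^{\mu(B)}\kappa_2$ are bounded. Lemma \ref{frame}, applied to $A'B'$, gives \eqref{flat}.
\end{proof}

Let $h=\lim L^{-1}\log|\B_L|$. Then $h>0$, and $|\B_L|\ge e^{hL}$.

\begin{corollary}\label{poly}
$|\B_L|\ll L^re^{hL}$.
\end{corollary}

\begin{proof}
Let $X$ be the set of $\gamma\in\B_L$ with $\mu(\gamma)$ in a given unit cube. For $w_1,\dots,w_m\in X$ form $w_mf_{m-1}\cdots f_1w_1$, choosing $f_{m-1},\dots,f_1$ in turn by Lemma \ref{generic}. By \eqref{flat} and discreteness, the product and the $f_j$ leave $O(1)$ choices for $w_1$, then $O(1)$ for $w_2$, and so on. So $|X|^m\le C^m|\B_{m(L+C)}|$, which gives $|X|\ll e^{hL}$. There are $O(L^r)$ cubes.
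\end{proof}

\section{Generalities on geodesic words}\label{words}

Order $S$, and identify each element of $\Gamma$ with its lexicographically first geodesic word, its \emph{normal form}. Subwords of normal forms are normal forms. Let $\Omega$ be the space of sequences $s=(s_\tau)_{\tau\in\Z}$ in which every $s_b\cdots s_{a+1}s_a$ is a normal form. Put $g_\tau=s_\tau\cdots s_1$.

Write $\Ent$ for Shannon entropy. For a random element $\gamma$ of length $L$ and a random variable $y$, put
\[
\df(\gamma\mid y)=\log|\B_L|-\Ent(\gamma\mid y)\ge0.
\]
This \emph{deficiency} bounds the mutual information of $\gamma$ and $y$. We use three rules without further comment.
\begin{itemize}
\item If $y,y'$ are independent given $\gamma$, then $\df(\gamma\mid y,y')\le\df(\gamma\mid y)+\df(\gamma\mid y')$.
\item If $y'$ is discrete, then $\df(\gamma\mid y,y')\le\df(\gamma\mid y)+\Ent(y')$.
\item After conditioning on an event of probability $q$, the deficiency is at most $(\df(\gamma\mid y)+1)/q$.
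\end{itemize}

\subsection{States}
Let $Z$ be a finite product of Grassmannians of representations of $G(\C)$. The shift acts on $\Omega\times Z$, sending $z$ to $s_1z$. We write $z_\tau=g_\tau z$. An invariant probability measure is \emph{forward} if $\Ent(s_1\mid s_{\le0},z)=h$, and \emph{backward} if $\Ent(s_0\mid s_{\ge1},z)=h$. It is a \emph{state} if it is both.\footnote{These are modelled on the $u$-, $s$- and $su$-states in the invariance principle of Ledrappier and Avila--Viana \cite{AV}.}

Both entropies are always at most $h$, and invariant sets are measurable with respect to both conditioning $\sigma$-algebras. So the three properties pass to ergodic components. By Corollary \ref{poly}, forward and backward measures satisfy, respectively,
\begin{equation}\label{small}
\df(g_L\mid s_{\le0},z)=O(\log L),\qquad\df(g_L\mid s_{>L},z_L)=O(\log L).
\end{equation}
An \emph{extension} of a state is a state on $\Omega\times Z\times Z'$ projecting onto it. Adjoining an equivariant function of $z$ gives an extension.

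\begin{lemma}\label{limit}
Let $\gamma$ be a random element of length $L$ and $y$ a random point of $Z$, with $L\to\infty$. Average the laws of the first $L$ shifts of $(\gamma,y)$, and take a weak limit. The limit is forward if $\df(\gamma\mid y)=o(L)$, and backward if $\df(\gamma\mid\gamma y)=o(L)$.
\end{lemma}

\begin{proof}
Fix $m$ and a finite partition $\xi$ of $Z$ whose boundaries have limit measure zero. In $\Ent(\gamma\mid y)=\sum_\tau\Ent(s_{\tau+1}\mid s_1,\dots,s_\tau,y)$, condition only on the last $m$ letters and on $\xi(g_\tau y)$. This increases each term. By concavity, the limit satisfies $\Ent(s_1\mid s_{1-m},\dots,s_0,\xi)\ge h$. Now let $m\to\infty$ and refine $\xi$. The backward case is symmetric.
\end{proof}

If part of $(\gamma,y)$ is sampled from an ergodic measure, conditioned on an event of probability bounded below, then the limit projects onto that measure.

\subsection{Tame subspaces}
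For an ergodic measure, Oseledets' theorem splits every representation, and every equivariant subspace, according to Lyapunov exponents. Let $[M]_T$ be the point nearest to $M$ in a fixed maximal $e^{-T}$-separated subset of a Grassmannian. A random subspace $M$ is \emph{tame} if $\Ent([M]_T)=o(T)$. A semialgebraic function of tame subspaces is tame, because it is Lipschitz on a set of probability arbitrarily close to $1$.

The subspace in the next lemma is an analogue of one introduced by Furstenberg and Kifer \cite{FK}.

\begin{lemma}\label{slow}
Let $V$ be a representation and $c\in\mathbb R$. Every ergodic state has an ergodic extension by a tame subspace $M\subset V$, possibly zero, with all exponents $\le c$, and with this property: in any further ergodic extension, an adjoined subspace of $V$ with all exponents $\le c$ lies in $M$. The same holds with $\ge c$.
\end{lemma}

\begin{proof}
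Adjoin a subspace $M$ with exponents $\le c$ so that the resulting measure is ergodic and forward, with $\dim M$ as large as possible. The stated property follows by taking sums.

Choose $\delta>0$ such that $V$ has no exponent in $(c,c+2\delta]$. Let $M'$ be a conditionally independent copy of $M$ given $g_T$. With probability tending to $1$ we have $\|g_T|_{M'}\|\le e^{(c+\delta)T}$. Suppose that, with probability bounded below along a subsequence, $M'$ has a unit vector $y$ at distance at least $e^{-\delta T}$ from $M$. Choose $y$ as a function of $(M,M')$. Then $g_T$ expands $(M+\C y)/M$ by at most $e^{(c+2\delta)T}$, and $\df(g_T\mid z,M,y)=o(T)$. An ergodic component of the limit in Lemma \ref{limit} contradicts the maximality of $M$.

So $M'$ is within $O(e^{-\delta T})$ of $M$ with probability tending to $1$. Hence
\[
\Ent([M]_{\delta T}\mid g_T)=\Ent([M]_{\delta T}\mid g_T,M')=o(T),
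\]
and $M$ is tame by \eqref{small}.

Finally, for $C$ large the orbit of $g_T^{-1}[g_TM]_{CT}$ stays within $o(1)$ of that of $M$ up to time $T$. By tameness, $\df(g_T\mid z_T,[g_TM]_{CT})=o(T)$. So Lemma \ref{limit} shows that our measure is also backward. For $\ge c$, reverse time.
\end{proof}

\begin{lemma}\label{eigen}
If an ergodic state has a tame line $\ell\subset V_k$ which is an equivariant function of $z$, then it has an ergodic extension by a line in $V_k$ with exponent $\le0$.
\end{lemma}

\begin{proof}
By (H1), a direct sum $V$ of copies of $V_k$ is defined over $\Bbbk$, and $\Gamma$ acts on it with bounded denominators. It suffices to find the line in $V$, and then to project it to a summand.

Put $\hat\ell_\tau=[g_\tau\ell]_T$. Let $\mathcal A_\tau(K)\subset\operatorname{End}V$ be the span of the elements of $\B_K$ that move $\hat\ell_\tau$ by at most $e^{-T/2}$. The expected dimension of $\mathcal A_\tau(K)$ is bounded and increases with $K$. So as $T\to\infty$ we can choose $K$ and $L$ with
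\[
K+\Ent(\hat\ell_0)=o(L),\qquad L=o(T),
\]
such that $\mathcal A_L(K)=\mathcal A_L(2L)$ with probability tending to $1$.

Let $\delta_1,\delta_2,\dots$ be a basis of $\mathcal A_L(K)$ chosen among its generators. Each $\delta_j$ has $\hat\ell_L$ as an approximate eigenvector. So it has an eigenvalue $\theta_j$ with $\|(\delta_j-\theta_j)|_{\hat\ell_L}\|\le e^{-cT}$, for a fixed $c>0$. Stack the matrices $\delta_j-\theta_j$. The maximal minors have bounded degree and denominator, have conjugates at most $e^{O(K)}$, and are themselves at most $e^{-cT+O(K)}$. Therefore they vanish. Cramer's rule now gives a common eigenvector $y$ of $\mathcal A_L(K)$, depending only on $\hat\ell_L$. Its entries are algebraic integers of bounded degree, with conjugates at most $e^{O(K)}$. Its conjugates $y^\sigma$ over $\Bbbk$ are common eigenvectors too.

If $\gamma,\gamma'$ are two values of $g_L$ that occur with the same $(\hat\ell_0,\hat\ell_L)$, then $\gamma'\gamma^{-1}\in\mathcal A_L(2L)$. So the lines through $y^\sigma$ and $g_L^{-1}y^\sigma$ are determined by $(\hat\ell_0,\hat\ell_L,\sigma)$, which has entropy $o(L)$. A nonzero integer of $\Bbbk$ has modulus at least $1$, so we can choose $\sigma$ with $\|g_L^{-1}y^\sigma\|\gg1$. Then $g_L$ expands the line through $g_L^{-1}y^\sigma$ by at most $e^{o(L)}$. Apply Lemma \ref{limit} and take an ergodic component.
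\end{proof}

\section{Cancellation}\label{cancellation}

This section and the next two prove the following.

\begin{theorem}\label{gap}
Let $V$ be a nontrivial irreducible representation of $G(\C)$. There is $c>0$ such that, uniformly over lines $y,y'\subset V$,
\[
\#\{\gamma\in\B_L:\gamma y=y'\}\ll e^{(h-c)L}.
\]
\end{theorem}

Suppose this fails. Then for arbitrarily large $L$ there are $e^{hL-o(L)}$ elements of length $L$ taking some $y$ to some $y'$. Lemma \ref{limit} gives a state on $\Omega\times\mathbb P(V)$. We make two extremal choices.

First, among all ergodic states consisting of a partial flag in each of $V,V_1,\dots,V_r$, take one with the largest total number of subspaces. Second, replace it by an ergodic extension in which the Lie algebra $\fh$ of the stabilizer of $z$ has the least possible dimension. Let $H$ be the corresponding connected group. Then $H\ne G(\C)$, and
\begin{equation}\label{minimal}
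\text{$H$ preserves every subspace adjoined in a further ergodic extension.}
\end{equation}
We fix this state. Its Lyapunov vector $\lambda=\lim\mu(g_L)/L$ is nonzero, since $h>0$ and $\Gamma$ is discrete. Hence $\omega_i(\lambda)>0$ for all $i$.

\begin{lemma}\label{conformal}
Let $F$ be the smallest nonzero member of the flag in $V_i$, and suppose that its top exponent is not simple. Let $\sigma_1\ge\sigma_2$ be the two largest singular values of $g_L|_F$. Then $\Ex\log(\sigma_1/\sigma_2)\ll L^\eta$ for every $\eta>0$.
\end{lemma}

\begin{proof}
We may assume $\eta<1$. Let $u(L)=\Ex\log\|g_L|_F\|$, and let $\chi$ be the top exponent. It suffices to show that
\begin{equation}\label{defect}
2u(L)-u(2L)\ll L^\eta.
\end{equation}
Indeed, summing over the lengths $2^jL$ gives $u(L)\le\chi L+O(L^\eta)$, while $\Ex\log(\sigma_1\sigma_2)\ge2\chi L$ by subadditivity.

Let $p\in F$ be a unit vector in the most expanded image direction of $s_0\cdots s_{1-L}$ on the bundle $F$. If \eqref{defect} fails, then for arbitrarily large $L$ there is $t\ll L$ such that the event
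\[
\|g_Lp\|\le e^{-t}\|g_L|_F\|
\]
has probability $q\ge L^{\eta/2}/t$. Condition on this event. Choose $K$ with $(\log L)/q=o(K)$ and $K=o(t)$.

Let $d=\dim F$. For $0\le j\le d$ let $p_j$ be $g_{jK}p$, normalized. Put $B_j=s_L\cdots s_{jK+1}$, $w_j=B_{j+1}^{-1}B_j$ and $\mathcal G_j=(z_{jK},B_j)$. Then $p_j$ is within $e^{-t/2}$ of a hyperplane of $g_{jK}F$ determined by $\mathcal G_j$, namely the kernel of the top singular covector of $B_j$. Take $m_j=(10d^2)^j$ conditionally independent copies of $p_j$ given $\mathcal G_j$.

There are boundedly many wedge products of the copies at a level $j$ and the normalized $w_{j-1}$-images of those at level $j-1$. By the pigeonhole principle there are $T,T'$ with $K=o(T)$, $T=o(T')$, $T'=o(t)$ such that, with probability tending to $1$, none of these products has norm between $e^{-T'}$ and $e^{-T}$. Call a tuple independent if its wedge product has norm above $e^{-T}$. Let $R_j$ be the span of the first maximal independent tuple of copies of $p_j$. Because of the hyperplane, $0<\dim R_j<d$.

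The normalized $w_j$-image of a copy of $p_j$ is exchangeable with the copies of $p_{j+1}$. So it lies within $e^{-T'/2}$ of $R_{j+1}$, except with probability at most $d/m_{j+1}+o(1)$. With probability at least $1/2$ this holds for every copy and every $j$. In that case the dimensions of the $R_j$ do not decrease, so two consecutive ones agree. Thus for some $j$, with probability bounded below, $w_jR_j$ and $R_{j+1}$ have the same fixed dimension and are within $e^{-T'/3}$ of each other.

The copies of $p_j$ have mutual information at most $m_j\df(B_j\mid z_{jK},p_j)$ with $B_j$, given $z_{jK}$. The copies of $p_{j+1}$ are independent of $w_j$, given $\mathcal G_{j+1}$. So \eqref{small} gives
\[
\df(w_j\mid z_{jK},R_j)+\df(w_j\mid z_{(j+1)K},R_{j+1})\ll(\log L)/q=o(K).
\]
Along $w_j$ the orbits of $R_j$ and $w_j^{-1}R_{j+1}$ stay within $o(1)$ of each other. By Lemma \ref{limit} their common limit is a state. It has all our flags and also a proper subspace of $F$, contrary to our first extremal choice.
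\end{proof}

\section{Rational vertices}\label{rationality}

We start with a fact about algebraic groups. We identify simple roots with nodes of the Dynkin diagram.

\begin{lemma}\label{structure}
Let $H'\neq G(\C)$ be a connected algebraic subgroup whose Lie algebra contains $\fu(E)$, for a vertex $E$ of type $i$. Let $Q$ be minimal among the parabolic subgroups containing $H'$. Let $D$ be the component of $i$ in the diagram of the Levi factor of $Q$, let $L_D$ be the corresponding simple factor, and let $\partial D$ be the set of neighbors of $D$. If $i$ is not in that diagram, put $D=\emptyset$ and $\partial D=\{i\}$. For $k\in\partial D$ let $Y_k$ be the vertex of type $k$ fixed by $Q$.

Then $Q\cap P(E)$ contains a Borel subgroup, $H'E=QE$, and $\partial D\ne\emptyset$. Moreover $H'$ contains the normal subgroup of $Q$ generated by $L_D$ and the groups $\exp\fu(Y_k)$.
\end{lemma}

\begin{proof}
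Choose a maximal torus in $Q\cap P(E)$. No root is positive on the cocharacter defining $P(E)$ and negative on the one defining $Q$. So these cocharacters lie in a common closed chamber, which gives the Borel subgroup. If $D=\emptyset$ then $Q\subset P(E)$, and we are done.

Otherwise, the image of $H'$ in the Levi quotient lies in no proper parabolic subgroup, so it is reductive by the Borel--Tits theorem. Its Lie algebra meets $\mathrm{Lie}\,L_D$ in a reductive subalgebra, which contains the nilradical $\fu'$ of a proper parabolic subalgebra $\mathfrak p'$. Let $\mathfrak m$ be the orthogonal complement of this reductive subalgebra for the Killing form. Then $\mathfrak m\subset\mathfrak p'$, so $[\fu',\mathfrak m]\subset\mathfrak m\cap\fu'=0$. Since $\fu'$ contains its own centralizer, $\mathfrak m=0$.

So the image of $H'$ contains $L_D$, and $H'E=QE$. Thus $H'$ contains the normal subgroup of $Q$ generated by $\exp\fu(E)$. That subgroup contains $L_D$. It therefore contains the root groups of the $\alpha_k$ with $k\in\partial D$, and hence the groups $\exp\fu(Y_k)$. As $H'$ is proper, $D$ is not the whole diagram.
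\end{proof}

Note that $Y_k$ is the only line of $V_k$ fixed by $H'$.

Call a vertex of type $i$ \emph{fast} if it lies in the top Oseledets space of $V_i$. Let $I$ be the set of $i$ such that, almost surely, $\fu(E)\subset\fh$ for some fast vertex $E$ of type $i$. Apply Lemma \ref{structure} to $H$, using the same $Q$ for all $i\in I$. By ergodicity we may take the type of $Q$ to be constant. Call the resulting components $D_i$.

\begin{lemma}\label{nonempty}
$D_i\ne\emptyset$ for every $i\in I$.
\end{lemma}

\begin{proof}
Otherwise the fast vertex $E$ is fixed by $H$, and is a function of $z$. Use Lemma \ref{slow} to adjoin $M_0\subset V_i$ for exponents $\ge\omega_i(\lambda)$, and $M_k\subset V_k$ for exponents $\le0$, where $1\le k\le r$. Then $E\subset M_0\ne V_i$. The connected stabilizer $H'$ of $(M_0,\dots,M_r)$ is proper, and it contains $H$ by \eqref{minimal}.

Apply Lemma \ref{structure} to $H'$. The vertices $Y_k$ that it gives are semialgebraic functions of $(M_0,\dots,M_r)$, so they are tame. The span of $H'E$ lies in $M_0$, so its determinant line has positive exponent. The group $\bigcap P(Y_k)$ acts on this line by a dominant character, which is a nonnegative combination of the $\omega_k$. Hence some $Y_k$ has positive exponent.

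For this $k$, Lemma \ref{eigen} shows that $M_k\ne0$. But $\fu(Y_k)$ preserves $M_k$, so $Y_k\subset M_k$. This is a contradiction.
\end{proof}

Let $\K=\bigcup_{i\in I}\partial D_i$, and adjoin to $z$ the $H$-fixed vertices $Y_k$ for $k\in\K$.

By (H1), the variety of vertices of type $k$ is defined over $\Bbbk$, and so is some Cartan power of $V_k$. Call the $\Bbbk$-points of the variety \emph{rational} vertices. Fix a $\Gamma$-invariant lattice in the Cartan power. A suitable power of the covolume of the lattice points on a line gives a height on rational vertices, with
\[
\hgt(\gamma Y)=\|\gamma|_Y\|\hgt(Y)\qquad(\gamma\in\Gamma).
\]
There are $e^{O(t)}$ rational vertices of height at most $e^t$.

\begin{lemma}\label{rational}
Let $k\in\K$. Then $Y_k$ is almost surely rational, and its exponent is $0$. If $t=o(L)$, then with probability tending to $1$ no rational vertex $Y\ne Y_k$ of type $k$ has both $\hgt(Y)\le e^t$ and $\hgt(g_LY)\le e^t$.
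\end{lemma}

\begin{proof}
First, $H$ has no eigenvector in the tangent space $\fg/\mathrm{Lie}\,P(Y_k)$. To see this, let $k\in\partial D_i$ and consider the normal subgroup of $Q$ in Lemma \ref{structure}. It is generated by unipotent elements, so it would fix such an eigenvector. Its fixed space is stable under a Borel subgroup of $Q$, whose only eigenline in the tangent space has weight $-\alpha_k$. But $L_{D_i}$ does not fix that line pointwise, since $k$ is adjacent to $D_i$.

Next we prove a uniqueness statement:
\begin{equation}\label{unique}
\df(g_L\mid z,Y)+\df(g_L\mid z_L,g_LY)=o(L)\ \Longrightarrow\ \Pr(Y\ne Y_k)\to0
\end{equation}
for random vertices $Y$ of type $k$. If it fails, condition on $Y\ne Y_k$ and apply Lemma \ref{limit} to $(z,Y,Y+Y_k)$. In the limit, $H$ preserves both the line and the plane, by \eqref{minimal}. So the limit line is $Y_k$, and the limit plane is tangent to the variety of vertices at $Y_k$. This gives an eigenvector in the tangent space, which is impossible.

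Apply \eqref{unique} to a conditionally independent copy of $Y_k$ given $g_L$. Since $g_L$ takes finitely many values, the law of $Y_k$ must be purely atomic. Now apply \eqref{unique} to $Y_k^\sigma$, for $\sigma\in\operatorname{Aut}(\C/\Bbbk)$. This is an equivariant function of $Y_k$, so every atom is fixed by every $\sigma$, and $Y_k$ is rational. Its exponent is $0$ because $\log\|s_1|_{Y_k}\|$ is a coboundary. The last assertion is again \eqref{unique}, since such a $Y$ and its image have entropy $o(L)$.
\end{proof}

The cocycle reduces to the parabolic subgroup $P=\bigcap_{k\in\K}P(Y_k)$. Let $\lambda'$ be its Lyapunov vector in the Levi quotient. It is a Weyl conjugate of $\lambda$, because a block triangular cocycle has the exponents of its diagonal blocks. It satisfies
\begin{equation}\label{drift}
\alpha_l(\lambda')\ge0\quad(l\notin\K),\qquad\omega_k(\lambda')=0\quad(k\in\K).
\end{equation}

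For $i\in I$ let $F_i$ be the span of $HE=PE$. It is the irreducible module of the Levi quotient with highest weight $\omega_i$. It contains a fast vertex, so $\omega_i(\lambda')=\omega_i(\lambda)$. Its top exponent is simple exactly when $\alpha_i(\lambda')>0$. Every nonzero $H$-invariant subspace of $V_i$ contains $F_i$. By maximality, $F_i$ is therefore the smallest member of our flag in $V_i$. Put
\[
J=\{i\in I:\alpha_i(\lambda')>0=\alpha_i(\lambda)\}.
\]
Lemma \ref{roots} in the Appendix gives at once:

\begin{lemma}\label{two}
$|J|\le2$. Suppose that $J=\{i,j\}$ with $i<j$. If $G$ is not of type $A$, then $I=J$. If $G$ is of type $A$, then either $i<k<j$ for some $k\in\K$, or $k<i<j<k'$ for some $k,k'\in\K$.
\end{lemma}

\section{Counting elements of subgroups}\label{subgroups}

\subsection{Test vectors}
Consider a product $AfB$ as in Lemma \ref{generic}, and let $K$ be large. A \emph{past test vector} is a unit vector $y$ in one of a fixed finite list of representations. Put $\tilde y=\kappa_1^{-1}y$. Let $\Delta(y)$ be the set of weights $\chi$ such that some monomial in the $e_{\alpha_l}$ sends $\tilde y$ to a vector whose $\chi$-component has norm at least $e^{-K}$. A \emph{future test vector} is defined in the same way, with $\tilde y=\kappa_4y$ and the $e_{-\alpha_l}$.

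When choosing $f$ we always take as polynomials the coordinates of $n^+\tilde y$ for the past test vectors, and of $(n^-)^{-1}\tilde y$ for the future ones. We say that $y$ \emph{detects} $i$ if some unit element of $\fu_i^+$ (for the past) or of $\fu_i^-$ (for the future) sends $\tilde y$ to a vector of norm at least $e^{-K/2}$.

\begin{lemma}\label{pin}
Let $AfB=A'fB'$ be two such products. Put $x=B'B^{-1}$ and $v=\mu(B')-\mu(B)$. Let $y,y'$ be test vectors for them with $\Delta(y)=\Delta(y')$. Suppose that they are past vectors with $xy=cy'$, or future vectors with $xf^{-1}y=cf^{-1}y'$. Then
\[
\chi(v)=\log|c|+O(K)\qquad\text{for all }\chi\in\Delta(y).
\]
If $y$ detects $i$, then $\alpha_i(v)=O(K)$.
\end{lemma}

\begin{proof}
Take the past case. By \eqref{flat},
\begin{equation}\label{norm}
|c|\asymp\|e^vn^+\kappa_1^{-1}y\|\gg e^{\chi(v)-K}.
\end{equation}
Exchanging the two products gives $|c|^{-1}\gg e^{-\chi(v)-K}$.

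If $|\alpha_i(v)|$ is a large multiple of $K$, it follows that no two weights in $\Delta(y)$ differ by $\alpha_i$. Then every monomial involving $e_{\alpha_i}$ sends $\tilde y$ to $O(e^{-K})$, so $y$ does not detect $i$. The future case is the same, since $n^+\kappa_1^{-1}f^{-1}=t^{-1}(n^-)^{-1}\kappa_4$.
\end{proof}

In an irreducible representation, $\Delta(y)$ contains the highest weight for a past vector and the lowest weight for a future vector. This follows by compactness, as $K$ is large.

\subsection{Insertions}
Sample $(s,z)$ from our state, and choose random times $0=\tau_0<\tau_1<\dots<\tau_m<\tau_{m+1}=R$. They cut $g_R$ into blocks $w_j=s_{\tau_j}\cdots s_{\tau_{j-1}+1}$. Put $A_{m+1}=w_{m+1}$ and $A_j=A_{j+1}f_jw_j$, with $f_j$ given by Lemma \ref{generic}.

The tuple $\mathbf w$ of blocks determines both $g_R$ and the tuple $\boldsymbol\tau$ of times. So $\Ent(\mathbf w\mid z)\ge hR+\Ent(\boldsymbol\tau\mid s,z)$. On the other hand $A_1$ has length at most $R+O(m)$. Therefore
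\begin{equation}\label{count}
\Ent(\boldsymbol\tau\mid s,z)\le\Ent(\mathbf w\mid A_1,z)+O(\max m)+o(R).
\end{equation}
We contradict this by fixing a large $L$ and letting $R\to\infty$.

To bound the right side we reveal some \emph{side information}, and then recover $w_1,w_2,\dots$ in turn. The side information always includes the $f_j$ and the sets $\Delta(y)$, at a cost of $O(1)$ per cut. At step $j$ we compare two samples with the same $A_1$, $z$, side information and $w_1,\dots,w_{j-1}$. Put
\[
x=w_j'w_j^{-1},\qquad v=\mu(w_j')-\mu(w_j).
\]
By \eqref{flat}, there are $O(1)$ candidates for $w'_j$ with $v$ in a given unit cube.

The points of $Z$ at the two cuts differ by $x$, so their Pl\"ucker vectors serve as past test vectors. We note two consequences.

(a) Let $i\notin I$. As the length of a block ending at a given time grows, its most expanded image vertex in $V_i$ approaches the compact set of fast vertices $E$. For none of these does $\fu(E)$ fix the point of $Z$. So if $K$ is large then, with probability close to $1$, a Pl\"ucker vector detects $i$ for all sufficiently long blocks ending at that time.

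(b) If $Y_k$ has bounded height at both cuts, then $|c|\asymp1$ in Lemma \ref{pin}. Hence $\omega_k(v)=O(K)$.

\subsection{The case $|J|=2$, with $G$ not of type $A$}
Here $I=J$. Fix $k\in\K$ and a large constant $K$, and let $\varepsilon>0$. Call a time \emph{good} if $\hgt(Y_k)\le K$ at that time, and if for every $l\ge L$ the block $w$ of length $l$ ending there has $|\mu(w)-l\lambda|\le\varepsilon l$ and has every $i\notin I$ detected. For large $L$, a time is good with probability at least $1/2$. The constant $K$ does not depend on $\varepsilon$.

List the good times in $(0,R)$ and divide the list into runs of $L$. Choose one cut uniformly from every second complete run. Then $m\le R/(2L)$, $\Ex m\ge R/(5L)$ for large $R$, and $\Ent(\boldsymbol\tau\mid s,z)=\Ex m\cdot\log L$.

By (a) and (b), $v$ lies within $O(1)$ of the line defined by $\omega_k=0$ and $\alpha_i=0$ for $i\notin J$. Let $l,l'$ be the lengths of $w_j,w_j'$. Since $\omega_k(\lambda)>0$, we get $|l-l'|\ll1+\varepsilon l$, and then $|v|\ll1+\varepsilon l$. So there are $O(1+\varepsilon l)$ candidates at this step. By concavity of the logarithm, \eqref{count} gives
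\[
\log L\le\log(1+\varepsilon L)+O(1).
\]
This is false for small $\varepsilon$ and large $L$.

\subsection{The remaining cases}
Fix $\varepsilon=1/(10r)$ and put $K=L^\varepsilon$. Let $R=2(m+1)L$, and choose the $\tau_j$ independently and uniformly in $[2jL,2jL+L)$. All blocks have length between $L$ and $3L$.

We add two kinds of test vectors at the cut $\tau_j$. As past vectors, take the normalized images under $w_j$ of an orthonormal basis of $F_i$ at time $\tau_{j-1}$, for $i\in I$. As future vectors, take the $Y_k$ at time $\tau_j$. Call the cut \emph{good} if the following hold for all $k\in\K$, with a suitable constant $C$.
\begin{enumerate}
\item The height of $Y_k$ is at most $C$ at times $\tau_j$ and $\tau_{j+1}$.
\item The last assertion of Lemma \ref{rational} holds for $w_{j+1}$, with $t=L^{1-\varepsilon/2}$.
\item Every $i\notin J$ is detected.
\item $\kappa_1^{-1}Y_k$ is at distance at least $1/C$ from the highest weight line, and $\kappa_4Y_k$ is at distance at least $1/C$ from the lowest.
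\end{enumerate}

We claim that for large $C$ and $L$ a cut is good with probability at least $1-\varepsilon$. Lemma \ref{rational} gives (1) and (2). By Lemma \ref{frame}, $w_{j+1}=be^{\mu(w_{j+1})}\kappa_4$ with $b$ bounded. So $\kappa_4$, like $\kappa_1$, is asymptotically adapted to the Oseledets spaces. This gives (4), since $Y_k$ has exponent $0$. For (3) there are three cases.
\begin{itemize}
\item If $i\notin I$, use (a).
\item If $i\in I$ and $\alpha_i(\lambda')=0$, use Lemma \ref{conformal}. With probability tending to $1$, two of the test vectors in $F_i$ make an angle at least $e^{-K/4}$. Since $\fu_i^+$ kills only one line of $V_i$, one of them detects $i$.
\item If $i\in I$ and $\alpha_i(\lambda)>0$, the fast vertex $E$ is unique, and $\kappa_4^{-1}\fu_i^-\kappa_4$ approaches a nilradical opposite to $\fu(E)$. These two nilradicals generate $\fg$, and $\fu(E)$ kills $Y_k$. So the future vector $Y_k$ detects $i$ with probability tending to $1$.
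\end{itemize}

We enlarge the side information. For every block, we reveal $\mu(w_j)$ to precision $L^{1-\varepsilon}$ and whether the cut $\tau_j$ is good. At a bad cut we reveal $\mu(w_j)$ to precision $1$. This costs at most $2r\varepsilon\log L+O(1)$ per cut. We will show that
\begin{equation}\label{goal}
v=O(K)\quad\text{at every good cut.}
\end{equation}
Then there are $O(K^r)$ candidates at each step, and \eqref{count} gives $\log L\le3r\varepsilon\log L+O(1)$, a contradiction.

First we check that Lemma \ref{pin} applies to the future vectors. Write $f=f_j$, and define $x_1\in\Gamma$ by $w_{j+1}'fw_j'=x_1w_{j+1}fw_j$. The factorizations of $A_j$ at the next cut are aligned. So Lemma \ref{frame} and the side information show that $x^{\pm1}$ and $x_1^{\pm1}$ have norm at most $\exp O(L^{1-\varepsilon})$. Let $Y_k'$ be the vertex at the cut of the second sample. Then $w_{j+1}$ takes $fx^{-1}f^{-1}Y_k'$ to $x_1^{-1}w_{j+1}'Y_k'$. By (1), both have height at most $\exp O(L^{1-\varepsilon})$. So (2) gives $xf^{-1}Y_k=f^{-1}Y_k'$, as required.

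We now know that $\alpha_i(v)=O(K)$ for $i\notin J$, and $\omega_k(v)=O(K)$ for $k\in\K$. If $|J|\le1$ this proves \eqref{goal}, since $\omega_k$ is positive on nonzero dominant vectors.

There remains $J=\{i,j\}$ in type $A_{n-1}$. If $G(\mathbb R)=\SU(p,q)$, then $\alpha_l(v)=\alpha_{n-l}(v)+O(1)$ for all $l$. So $v$ is again within $O(K)$ of a multiple of a fixed dominant vector, and \eqref{goal} follows.

Let $G=\SL(n)$. Up to $O(K)$, the function $l\mapsto\omega_l(v)$ on $[0,n]$ is piecewise linear, with breaks only at $i$ and $j$. It vanishes at $0$, at $n$ and on $\K$. By the future vectors it also vanishes at $n-k$ for $k\in\K$. By Lemma \ref{two} it vanishes identically, unless $n=2k$ for some $k\in\K$ with $i<k<j$. In that case it suffices to show that one of its slopes, that is, one coordinate of $v$, is $O(K)$.

In this last case $\Gamma$ has finite index, by (H2), and $k\ge2$. Let $X\subset\Q^n$ be the subspace with Pl\"ucker line $Y_k$. We claim that at a good cut, Lemma \ref{generic} can be satisfied by an $f$ for which $X\cap f^{-1}X$ is a line. This line is rational of bounded height, and $x$ maps it to its counterpart in the second sample. Let $y$ be a unit vector on it, and reveal the position of the largest coordinate of $n^+\kappa_1^{-1}y$. Then \eqref{norm} and its reverse show that the same coordinate of $v$ is $O(1)$.

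To prove the claim, consider the irreducible divisor
\[
\mathcal D=\{f\in G:X\cap f^{-1}X\ne0\}.
\]
Let $P_X$ be the stabilizer of $X$, and $P_X^1$ the subgroup with determinant $1$ on $X$. The group $\Gamma$ contains a unipotent $u$ such that $X\cap u^{-1}X$ is a line. The determinants on $X$ and on $u^{-1}X$ are independent characters of their common stabilizer, so $P_X^1uP_X^1=P_XuP_X$. This set is dense in $\mathcal D$. Since $\Gamma\cap P_X^1$ is Zariski dense in $P_X^1$, the set $\Gamma\cap\mathcal D$ is Zariski dense in $\mathcal D$.

Each condition in Lemma \ref{generic} excludes a hypersurface invariant under $U^-$ on the left or under $U^+$ on the right. If $\kappa_4\mathcal D\kappa_1$ lay in such a hypersurface, it would be a component of it. Then $U^-$ would fix $\kappa_4X$, or $U^+$ would fix $\kappa_1^{-1}X$, contrary to (4). By (1) there are only finitely many $X$, so the compactness argument of Lemma \ref{generic} applies.

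This proves \eqref{goal}, and with it Theorem \ref{gap}. \qed

\begin{corollary}\label{cosets}
There is $c>0$ such that $|\B_L\cap\gamma\Lambda|\ll e^{(h-c)L}$, uniformly over $\gamma\in\Gamma$ and over subgroups $\Lambda<\Gamma$ that are not Zariski dense.
\end{corollary}

\begin{proof}
Finite subgroups have bounded order. Otherwise the Lie algebra of the Zariski closure of $\Lambda$ is not an ideal. It gives a line in $\bigwedge\fg$ that is fixed by $\Lambda$ but not by $G$. Project this line to a nontrivial irreducible summand, and apply Theorem \ref{gap}.
\end{proof}

\section{Applications to thin sets}\label{thin}

A subset of $G(\Q)$ is \emph{thin} if it lies in a finite union of proper subvarieties and of sets $\pi(W(\Q))$, where $W$ is irreducible and $\pi\colon W\to G$ is generically finite of degree at least $2$. Write $G_q=G(\Z/q\Z)$. We need three known results.

\begin{theorem}[Serre {\cite[\S3.6]{Serre}}]\label{serre}
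If $\mathcal Z$ is thin, there are $\theta<1$ and a set of primes $p$ of positive density for which the image of $\mathcal Z\cap G(\Z)$ in $G_p$ has at most $\theta|G_p|$ elements.
\end{theorem}

\begin{theorem}[Quantitative strong approximation, see \cite{Breuillard}]\label{strong}
There is $C_0$, depending only on $G$, with the following property. If a symmetric subset of $G(\Z)$ with entries bounded by $M\ge2$ generates a Zariski dense subgroup, then it generates $G_p$ for every prime $p>M^{C_0}$.
\end{theorem}

\begin{theorem}[Varj\'u {\cite[Theorem 3]{Varju}}, Salehi Golsefidy--Varj\'u {\cite[\S4]{SGV}}]\label{flatten}
For each $\varepsilon>0$ there is $\delta>0$ with the following property. Let $q$ be squarefree with no small prime factors. Let $\nu$ be a probability measure on $G_q$ such that $\|\nu\|_2>|G_q|^{-1/2+\varepsilon}$ and $\nu(g\Lambda)<[G_q:\Lambda]^{-\varepsilon}$ for all cosets of proper subgroups. Then $\|\nu*\nu\|_2\ll\|\nu\|_2^{1+\delta}$.
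\end{theorem}

We combine these by the method of Bourgain and Gamburd \cite{BG} and the sieve of Lubotzky and Meiri \cite{LM}.

\begin{theorem}\label{main}
Let $G$ and $\Gamma$ be as in the Introduction, satisfying \textup{(H1)} and \textup{(H2)}, and let $S$ be any finite symmetric generating set of $\Gamma$. For every thin set $\mathcal Z\subset G(\Q)$ there is $c>0$ such that $|\mathcal Z\cap\B_R|\ll e^{-cR}|\B_R|$.
\end{theorem}

\begin{proof}
Let $\nu$ be the uniform measure on $\B_L$, and put $X=e^{AL}$ for a large constant $A$. Let $q$ be a prime in $[X,2X]$, or a product of two distinct such primes. By Goursat's lemma, a proper subgroup of $G_q$ has proper image in some $G_p$ with $p\mid q$. By Theorem \ref{strong}, the elements of $\B_L$ in one of its cosets lie in a coset of a subgroup of $\Gamma$ that is not Zariski dense. So by Corollary \ref{cosets}, every coset of a proper subgroup has $\nu$-measure at most $|G_q|^{-\varepsilon}$, for a fixed $\varepsilon>0$ and large $L$. Convolution powers inherit this bound, and we are free to decrease $\varep$.

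After boundedly many applications of Theorem \ref{flatten}, a convolution power has $\ell^2$ norm at most $|G_q|^{-1/2+\varepsilon}$. Nontrivial representations of $G_q$ have dimension $\gg X$. So for small $\varepsilon$, the nontrivial eigenvalues of this power are at most $X^{-1/4}$ in modulus. Hence there is $m$, independent of $L$, such that $\nu^{*m}$ is within $1/X$ of the uniform measure on each $G_q$, in total variation.

Take the $\gg X/\log X$ primes in $[X,2X]$ given by Theorem \ref{serre}. For each of them, consider the event that an element lies outside the reduction of $\mathcal Z\cap G(\Z)$. Under $\nu^{*m}$ these events have probability bounded below, and are pairwise independent up to $O(1/X)$. Chebyshev's inequality gives $\nu^{*m}(\mathcal Z)\ll(\log X)/X$.

Let $L=\lceil R/m\rceil$. Every element of $\B_R$ is a product of $m$ elements of $\B_L$, so
\[
|\mathcal Z\cap\B_R|\le|\B_L|^m\nu^{*m}(\mathcal Z)\le e^{hR-AR/m+o(R)}.\qedhere
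\]
\end{proof}

\section{Applications to characteristic polynomials}\label{charpoly}

We can now give the word metric form of Rivin's theorems on matrices.

\begin{theorem}
Let $\Gamma$ be a subgroup of finite index in $\SL(n,\Z)$, or a finitely generated Zariski dense subgroup of $\Sp(2g,\Z)$ or of $\SL(2g+1,\Z)$. Fix any finite symmetric generating set. There is $c>0$ such that all but $O(e^{-cR}|\B_R|)$ elements $\gamma\in\B_R$ have the following property. For every $m\ge1$, the characteristic polynomial of $\gamma^m$ is irreducible, and its Galois group is the full symmetric group for $\SL$, or $(\Z/2\Z)\wr S_g$ for $\Sp$.
\end{theorem}

\begin{proof}
The characteristic polynomial of the generic element of $G$ has the stated Galois group over $\Q(G)$. The specializations with a smaller group form a thin set \cite[\S3.3]{Serre}.

A ratio of two eigenvalues has bounded degree over $\Q$, so if it is a root of unity then it has bounded order. The matrices with such a ratio therefore lie in a proper subvariety. For any other matrix, the $m$-th powers of the eigenvalues are distinct, and Galois permutes them as it permutes the eigenvalues. Now apply Theorem \ref{main}.
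\end{proof}

\appendix
\section{A lemma on root systems}

\begin{lemma}\label{roots}
In an irreducible root system, let $\lambda\ne0$ be dominant, and let $\lambda'$ be a Weyl conjugate satisfying \eqref{drift} for some set $\K$ of nodes. Let $\Sigma=\{l:\omega_l(\lambda')<\omega_l(\lambda)\}$. Let $J$ be a set of nodes outside $\Sigma$ with $\alpha_i(\lambda')>\alpha_i(\lambda)$.

Then $|J|\le2$. Suppose that $J=\{i,j\}$ with $i<j$. Outside type $A$, every node lies in $\Sigma\cup J$. In type $A$, either $\K$ has a node between $i$ and $j$, or it has one node below $i$ and one above $j$.
\end{lemma}

\begin{proof}
The vector $\lambda-\lambda'$ is a positive combination of the simple coroots in $\Sigma$. So $J$ consists of neighbors of $\Sigma$, and $\lambda'$ lies in the orbit of $\lambda$ under the Weyl group of $\Sigma$.

Each component $C$ of $\Sigma$ contains some $k\in\K$, since otherwise $\lambda'$ would be dominant for $C$. Hence $\psi(\lambda)=0$ for some conjugate $\psi$ of $\omega_k$ under the Weyl group of $C$. Expand $\psi$ in simple roots. Its coefficients outside $C$ are positive, so some coefficient in $C$ is $\le0$. If no coefficient is negative, then $\alpha_l(\lambda)=0$ for all $l\notin C$, and $C$ must be the only component. We go through the types, numbered as in \cite{Bourbaki}.

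\emph{Type $A$.} The $\omega_l(\lambda')$ are the partial sums of a rearrangement of the decreasing coordinates of $\lambda$. Each component permutes a block of consecutive coordinates, and some partial sum vanishes inside that block. So the block contains a coordinate $\le0$, and a negative one unless it is initial. It also contains a coordinate $\ge0$, and a positive one unless it is final. Thus there is either one block, or exactly two, one initial and one final. The claim follows.

\emph{Types $B_r$, $C_r$.} If $r\notin C$, then $\psi$ has coordinates $0$ and $1$, so no coefficient is negative. Then $C$ is the only component, and it contains $1$. Otherwise there is a single component, containing $r$. In both cases $|J|\le1$.

\emph{Type $D_r$.} If $C\subset\{1,\dots,r-2\}$, the same argument shows that $C$ is the only component and contains $1$. It has two neighbors only when $C=\{1,\dots,r-2\}$. If $C=\{r-1\}$ or $\{r\}$, again no coefficient is negative, so $|J|\le1$.

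Otherwise there is a single component, containing $r-2$. If it has two neighbors, then up to symmetry it is $\{a,\dots,r-1\}$ with $2\le a\le r-2$. If $a\ge3$, then $r\ge5$, $k\ge3$, and $\psi$ has the same first two coordinates as $\omega_k$. All its coefficients are then positive. So $a=2$.

\emph{Types $E_6$, $E_7$, $E_8$.} Let $A$ and $A_C$ be the Cartan matrices of the diagram and of $C$, and let $k\mapsto k^*$ be the opposition involution of $C$. For $l\in C$, the coefficient of $\alpha_l$ in $\psi$ is at least
\[
(A^{-1})_{kl}-(A_C^{-1})_{kl}-(A_C^{-1})_{k^*l},
\]
and this lower bound decreases as $C$ grows. Take for $C$ the diagram with two of its three end nodes removed. The tables in \cite{Bourbaki} show that the bound is positive for all $k,l\in C$, except for $C=\{2,3,4,5\}$ in $E_6$ with $k=l=2$. It is positive for all proper connected subsets of that exceptional $C$.

So each component either contains two end nodes or is the exceptional one. In either case it contains the branch node, so there is only one component. In the first case it has at most one neighbor. In the second, its two neighbors are all the remaining nodes.

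\emph{Types $F_4$, $G_2$.} The claim can fail only if $\Sigma$ is a single interior node $k$ of $F_4$. But there $\omega_k-\alpha_k$ has positive coefficients.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AMS} H.~Abels, G.~Margulis, G.~Soifer, \emph{Semigroups containing proximal linear maps}, Israel J. Math. 91 (1995).
\bibitem{AV} A.~Avila, M.~Viana, \emph{Extremal Lyapunov exponents: an invariance principle and applications}, Invent. Math. 181 (2010).
\bibitem{Bourbaki} N.~Bourbaki, \emph{Groupes et alg\`ebres de Lie}, Chapitres IV--VI.
\bibitem{BG} J.~Bourgain, A.~Gamburd, \emph{Uniform expansion bounds for Cayley graphs of $\SL_2(\mathbb F_p)$}, Ann. of Math. 167 (2008).
\bibitem{Breuillard} E.~Breuillard, \emph{Approximate subgroups and super-strong approximation}, Groups St Andrews 2013; arXiv:1407.3158.
\bibitem{BCLM} E.~Breuillard, Y.~de Cornulier, A.~Lubotzky, C.~Meiri, \emph{On conjugacy growth of linear groups}, arXiv:1106.4773.
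\bibitem{CFFT} K.~Chawla, B.~Forghani, J.~Frisch, G.~Tiozzo, \emph{The Poisson boundary of hyperbolic groups without moment conditions}, preprint (2022).
\bibitem{Choi} I.~Choi, \emph{Counting pseudo-Anosovs as weakly contracting isometries}, preprint (2024).
\bibitem{DY} L.~Ding, W.~Yang, \emph{Growth gaps and exponential genericity in acylindrically hyperbolic groups}, arXiv:2607.25578.
\bibitem{FK} H.~Furstenberg, Y.~Kifer, \emph{Random matrix products and measures on projective spaces}, Israel J. Math. 46 (1983).
\bibitem{GN} A.~Gorodnik, A.~Nevo, \emph{Splitting fields of elements in arithmetic groups}, arXiv:1105.0858.
\bibitem{JKZ} F.~Jouve, E.~Kowalski, D.~Zywina, \emph{Splitting fields of characteristic polynomials of random elements in arithmetic groups}, Israel J. Math. 193 (2013).
\bibitem{LM} A.~Lubotzky, C.~Meiri, \emph{Sieve methods in group theory I: powers in linear groups}, J. Amer. Math. Soc. 25 (2012).
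\bibitem{Quint} J.-F.~Quint, \emph{Divergence exponentielle des sous-groupes discrets en rang sup\'erieur}, Comment. Math. Helv. 77 (2002).
\bibitem{Rivin} I.~Rivin, \emph{Counting reducible matrices, polynomials, and surface and free group automorphisms}, arXiv:math/0604489.
\bibitem{SGV} A.~Salehi Golsefidy, P.~Varj\'u, \emph{Expansion in perfect groups}, Geom. Funct. Anal. 22 (2012).
\bibitem{Serre} J.-P.~Serre, \emph{Topics in Galois theory}, Jones and Bartlett, 1992.
\bibitem{SY} A.~Skenderi, G.~Yehuda, \emph{Growth gaps and generating sets}, arXiv:2608.19101.
\bibitem{Varju} P.~Varj\'u, \emph{Expansion in $\SL_d(\mathcal O_K/I)$, $I$ square-free}, J. Eur. Math. Soc. 14 (2012).
\end{thebibliography}

\end{document}
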